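\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\G{\Gamma}
\def\d{\delta}
\def\D{\Delta}
\def\o{\omega}
\def\t{\tau}
\def\i{^{-1}}
\def\oG{\overline{G}}
\def\AG{\mathbb A^{\Gamma}}
\def\TG{\mathbb G_m^{\Gamma}}
\def\cx{\mathcal X}
\def\Fr{{\rm Fr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{ex}{Example}[section]

\begin{document}

\title[]{On the surjectivity of certain word maps on simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be an Engel word or, more generally, a word satisfying a combinatorial condition
which holds for all left-normed commutators. We show that the word map of $w$ is surjective on
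every simple algebraic group of adjoint type over an algebraically closed field, and on every
sufficiently large finite simple group of Lie type of bounded rank. This settles the
surjectivity problem for Engel words on semi-simple algebraic groups, and proves Shalev's
conjecture on Engel words for all but finitely many groups of Lie type of each rank.
The proof extends the word map to the open cell of the wonderful compactification, where the
equation to be solved becomes a transversal intersection at the closed orbit.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let ${\bf F}_d$ be the free group on $X_1, \ldots, X_d$. A word $w \in {\bf F}_d$ defines, for every
group $S$, a {\it word map} $w: S^d \to S$, whose image we denote by $w(S)$. Set
$[X, Y] = XYX\i Y\i$. The {\it Engel words} in two letters $X, Y$ are
\[
e_1 = [X, Y], \qquad e_{n} = [e_{n-1}, Y], \quad n \ge 2.
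\]

\subsection{}
Borel \cite{Bo} proved that every non-trivial word map on a connected semi-simple algebraic group is
dominant. Surjectivity is known for few words. We study two problems about it.

1) Is $e_n$ surjective on every connected semi-simple group over an algebraically closed field?
See \cite{Go} and the survey \cite{GKP}.

2) Is $e_n$ surjective on every non-abelian finite simple group? A positive answer was conjectured
by Shalev \cite{Sh}; see also \cite{BGG}.

For $n=1$, the first problem was solved by Ree \cite{Re}. The second is then Ore's conjecture, proved by
Ellers and Gordeev \cite{EG2} for groups of Lie type over fields that are not too small, and by
Liebeck, O'Brien, Shalev and Tiep \cite{LOST} in general.

Let $n \ge 2$. Bandman, Garion and Grunewald \cite{BGG} showed that $e_n$ is surjective on $PSL_2(q)$
for $q$ large with respect to $n$. Bandman and Zarhin \cite{BZ} showed that every word outside the second
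derived subgroup of ${\bf F}_d$ is surjective on $PSL_2(\mathbb C)$. Gordeev \cite{Go} proved that over an
algebraically closed field the image of $e_n$ contains the semi-simple elements and the unipotent
elements, and he obtained surjectivity for some groups of small rank and for compact groups (see
also \cite{ET}). The analogous problem for Lie algebras is treated in \cite{BGKP}. To our knowledge,
neither problem has been solved for groups of arbitrary rank. The general results on products of two words in
disjoint sets of letters, such as \cite{LST}, do not apply to Engel words.

\subsection{}\label{subsec-results}
Our method applies to the following class of words. Write $w = z_1 \cdots z_\ell$, where
$z_s = X_{i_s}^{\epsilon_s}$ and $\epsilon_s = \pm 1$. The expression need not be reduced. Given a
homomorphism $\nu: {\bf F}_d \to \mathbb Z$, define the {\it height} of $z_s$ by
\[
n_s = \nu(z_1 \cdots z_{s-1}) \;\; \mbox{if} \; \epsilon_s = 1, \qquad
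n_s = \nu(z_1 \cdots z_{s}) \;\; \mbox{if} \; \epsilon_s = -1.
\]

\begin{dfn}\label{dfn-fibred}
{\em The word $w$ is {\it fibred} if there are an expression of $w$, a homomorphism $\nu$ with $\nu(w)=0$,
and letters $X_i, X_j$ (possibly equal) in the expression, such that exactly one occurrence of
$X_i^{\pm 1}$ has the greatest height among the occurrences of $X_i^{\pm 1}$, and exactly one occurrence of
$X_j^{\pm 1}$ has the least height among the occurrences of $X_j^{\pm 1}$.}
\end{dfn}

The Engel words are fibred, and so are all left-normed commutators of the letters, with arbitrary
repetitions (Lemma \ref{lem-words}). The condition is modelled on Brown's criterion \cite{Br} for a
one-relator group to map onto $\mathbb Z$ with finitely generated kernel; see Remark \ref{rmk-Brown}.

Following Pop \cite{Po}, a field ${\bf k}$ is {\it large} if the ${\bf k}$-points of every smooth irreducible
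${\bf k}$-variety having a ${\bf k}$-point are Zariski dense. Algebraically closed fields, $\mathbb R$,
$\mathbb Q_p$ and fields of Laurent series are large, and large fields are infinite.

We prove (see Theorem \ref{thm-large}, Corollary \ref{cor-closed}, and Theorem \ref{thm-finite}) that for
every fibred word $w$,

1) if $G$ is a split simply connected simple group over a large field ${\bf k}$, then $w(G({\bf k}))$ contains
every non-central element of $G({\bf k})$;

2) over an algebraically closed field of any characteristic, $w$ is surjective on every connected semi-simple
group of adjoint type, and $e_n$ is surjective on every connected semi-simple group;

3) for every $r$, the word $w$ is surjective on all but finitely many finite simple groups of Lie type of rank
at most $r$, the twisted, Suzuki and Ree groups included.

Thus the first problem has a positive answer, and Shalev's conjecture holds for large groups of bounded
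rank. We do not prove the conjecture for alternating groups, or for fields that are small relative to $n$ and
the rank. Some hypothesis on $w$ is needed in 3): by \cite{JLO}, there are words which are not proper powers
and which fail to be surjective on infinitely many groups $PSL_2(q)$.

\subsection{}
The approach comes from the work of He and Lu \cite{HL} on the wonderful compactification $\oG$ of \cite{DP}.
Building on Richardson \cite{Ri}, they show that pieces stable under the diagonal of $G \times G$ meet the
$B^- \times B$-orbits transversally and irreducibly, also in the boundary of $\oG$. They deduce that two
such strata meet as soon as their closures do. We use this principle to solve equations. For a fibred word, a suitable
restriction of the word map extends to the open cell of $\oG$, and on the closed orbit it becomes the
multiplication map $U^- \times U \to G$ ($\S$\ref{subsec-extension}). If a conjugacy class meets $U^-U$
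transversally at some point, the resulting solution in the boundary is a limit of solutions in the interior.

Richardson's criterion for transversality does not apply to $U^- \times U$, since the sum of its Lie algebra and
the diagonal is too small. We prove what is needed in $\S$\ref{sec-inter}. That every non-central class meets
$U^-U$ is a case of the Gauss decomposition with prescribed semi-simple part of Ellers and Gordeev
\cite{EG1} (see also \cite{CEG}), and its additive version was applied to Engel polynomials in \cite{BGKP}.
As in that work, we adjust the semi-simple part by conjugation in subgroups of rank one. We need in addition
that a specific open part of the intersection is transversal and irreducible. Irreducibility is what
allows us, in $\S$\ref{sec-finite}, to intersect with the graph of a Frobenius map.

\subsection{}\label{subsec-notation}
The following notation is used throughout.

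Let ${\bf k}$ be a field of characteristic $p \ge 0$ and let $G$ be a split simply connected simple group over
${\bf k}$. Varieties are identified with their $\bar{\bf k}$-points. Let $B = HU$ and $B^- = HU^-$ be opposite
Borel subgroups, where $H$ is a split maximal torus. Let $W$ be the Weyl group, $\G$ the set of simple roots,
and $r = |\G|$. For $J \subset \G$, let $P_J \supset B$ be the standard parabolic subgroup, and let $U_J$ and
$U_J^-$ be the unipotent radicals of $P_J$ and of its opposite. We write $x^h = h\i x h$.

For $\a \in \G$, let $\varphi_\a: SL_2 \to G$ be the corresponding homomorphism and $G_\a$ its image. Let
$x_\a(s)$ and $x_{-\a}(s)$ be the images of the upper and lower unitriangular matrices with off-diagonal entry $s$,
and let $U^{\pm \a}$ be the root subgroups. Let $V_\a$ be the simple module whose highest weight is the
fundamental weight $\o_\a$, with highest weight vector $v_\a$. Define $v'_\a$ by
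$x_{-\a}(s) v_\a = v_\a + s v_\a'$, and let $\xi_\a, \xi_\a' \in V_\a^*$ be the weight vectors dual to
$v_\a, v'_\a$. For $x \in G$, set
\[
m_\a(x) = \begin{pmatrix} \xi_\a(x v_\a) & \xi_\a(x v'_\a) \\ \xi'_\a(x v_\a) & \xi'_\a(x v'_\a) \end{pmatrix}
= \begin{pmatrix} \D_\a(x) & \D_\a^+(x) \\ \D_\a^-(x) & \ast \end{pmatrix}.
\]
The entries are generalized minors in the sense of \cite{FZ}. The properties that we use are proved in the Appendix.

\section{Intersections of conjugacy classes with $U^-U$}\label{sec-inter}

\subsection{}
Fix $g \in G$. For $h \in G$ and $\a \in \G$, put
\[
D_\a(h) = \D_\a(g^h), \qquad D_\a^\pm(h) = \D_\a^\pm(g^h),
\]
and let $\d_g = (D_\a)_{\a \in \G}: G \to \AG$. By Lemma \ref{lem-minors} in the Appendix,
\[
Y_g := \{h \in G: \; g^h \in U^-U\} = \d_g\i(1, \ldots, 1).
\]
Every irreducible component of $Y_g$ has dimension at least $\dim G - r$ and is stable under right
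multiplication by $H$.

\begin{lem}\label{lem-transversal}
Let $h \in Y_g$ and write $g^h = ba$ with $b \in U^-$ and $a \in U$. Assume that for each $\a \in \G$, at least one of
$D_\a^+(h)$ and $D_\a^-(h)$ is non-zero. Then $\d_g$ is smooth at $h$, and the map
\[
U^- \times U \times G \longrightarrow G: \;\; (b', a', h') \longmapsto h' b' a' {h'}\i
\]
is smooth at $(b, a, h)$.
\end{lem}

{\bf Proof.} By Lemma \ref{lem-minors}, along the curves $s \mapsto h x_{-\a}(s)$ and $s \mapsto h x_\a(s)$ all
coordinates of $\d_g$ other than $D_\a$ are constant, while $D_\a$ has derivative $D_\a^+(h)$ and $-D_\a^-(h)$
respectively. So the differential of $\d_g$ at $h$ is surjective. The tangent space of $U^-U$ at $g^h$ is the
kernel of the differential of $(\D_\a)_{\a \in \G}$. Hence this tangent space and the image of the differential of
$l \mapsto (g^h)^l$ at $l = 1$ span the tangent space of $G$ at $g^h$. This gives the second statement. \qed

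\subsection{}\label{subsec-Ycirc}
The Dynkin diagram is a tree, so we can fix a decomposition $\G = \G_+ \sqcup \G_-$ in which neither part contains two
adjacent roots. Set
\begin{align*}
G_g^\circ &= \{h \in G: \; D_\a^+(h) \neq 0 \; \mbox{for} \; \a \in \G_+, \;\;
D_\b^-(h) \neq 0 \; \mbox{for} \; \b \in \G_-\},\\
Y_g^\circ &= Y_g \cap G_g^\circ.
\end{align*}
Lemma \ref{lem-transversal} applies to every point of $Y_g^\circ$.

\begin{prop}\label{pr-irreducible}
If $g$ is not central, then $Y_g^\circ$ is non-empty and irreducible. If moreover $g \in G({\bf k})$ and ${\bf k}$ is
infinite, then $Y_g^\circ$ has a ${\bf k}$-point.
\end{prop}

{\bf Proof.} By Lemma \ref{lem-span} 3) in the Appendix, $G_g^\circ$ is a dense open subset of $G$. For
$h \in G_g^\circ$, define
\[
h_1 = h \prod_{\a \in \G_+} x_{-\a}\!\left(\frac{1 - D_\a(h)}{D_\a^+(h)}\right), \qquad
h_2 = h_1 \prod_{\b \in \G_-} x_{\b}\!\left(\frac{D_\b(h) - 1}{D_\b^-(h)}\right).
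\]
We apply Lemma \ref{lem-minors} to one factor at a time. Right multiplication by $x_{-\a}(s)$, $\a \in \G_+$, adds
$sD_\a^+$ to $D_\a$ and fixes $D_\g$ for $\g \neq \a$. It also fixes $D_{\a'}^+$ for all $\a' \in \G_+$ and $D_\b^-$
for all $\b \in \G_-$. In the same way, right multiplication by $x_\b(s)$, $\b \in \G_-$, subtracts $s D_\b^-$ from
$D_\b$, and fixes $D_\g$ for $\g \neq \b$ and all the functions defining $G_g^\circ$. Therefore
$h_2 \in Y_g^\circ$.

The morphism $h \mapsto h_2$ is the identity on $Y_g^\circ$. Thus $Y_g^\circ$ is the image of the irreducible
variety $G_g^\circ$. If $g \in G({\bf k})$, the morphism is defined over ${\bf k}$, and if ${\bf k}$ is infinite, then
$G({\bf k})$ is dense in $G$. \qed

\subsection{}\label{subsec-degenerate}
The rest of this section is needed only for the finite groups of types ${}^2A_{2n}$, ${}^2B_2$, ${}^2G_2$ and
${}^2F_4$. We assume that
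\begin{equation}\label{eq-Cartan}
-\langle \a, \b^\vee \rangle \in \{0, 1, p\} \qquad \mbox{for all distinct} \; \a, \b \in \G.
\end{equation}

\begin{lem}\label{lem-adjacent}
Assume (\ref{eq-Cartan}). Let $Z$ be an irreducible component of $Y_g$, and let $\a, \b \in \G$ be adjacent. If
$D_\a^+ D_\a^-$ vanishes on $Z$, then so does $D_\b^+ D_\b^-$.
\end{lem}

{\bf Proof.} Suppose not. We first reduce to rank two. Choose $h \in Z$ lying on no other component of $Y_g$, with
$D_\b^+(h) D_\b^-(h) \neq 0$. Let $J = \{\a, \b\}$ and let $M$ be the group generated by $G_\a$ and $G_\b$. It is simply
connected. Since $g^h \in U^-U$, we have $g^h \in U_J^- g' U_J$ for some $g' \in (U^- \cap M)(U \cap M)$. By Lemma
\ref{lem-minors}, for $l \in M$,
\[
m_\g(g^{hl}) = m_\g({g'}^l) \;\; \mbox{for} \; \g \in J, \qquad D_\g(hl) = 1 \;\; \mbox{for} \; \g \notin J.
\]
So if $Z'$ is a component through $1$ of the variety $Y_{g'} \subset M$, then $hZ' \subset Y_g$, and hence
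$hZ' \subset Z$. Replacing $(G, g, Z)$ by $(M, g', Z')$, we may assume that $\G = \{\a, \b\}$.

As $Z$ is irreducible, one of $D_\a^\pm$ vanishes on it. Using the transposition of $\S$\ref{subsec-app-minors}, we may
assume that $D_\a^-$ does. Let $E$ be the closure of $Z G_\b$. It is irreducible, and $D_\a = 1$ on $E$.

We claim that $D_\a^- = 0$ on $E$. Let $h \in Z$ lie on no other component of $Y_g$ and satisfy $D_\b^+(h) \neq 0$. Such
points are dense in $Z$. On the open set $O = \{l \in G_\b: D_\b^+(hl) \neq 0\}$, the morphism
\[
l \longmapsto h\, l\, x_{-\b}\!\left(\frac{1 - D_\b(hl)}{D_\b^+(hl)}\right)
\]
takes values in $Y_g$ and sends $1$ to $h$. So it takes values in $Z$. Since $D_\a^-$ is invariant under right
multiplication by $U^{-\b}$, we get $D_\a^-(hl) = 0$ for $l \in O$. The claim follows.

The function $D_\b$ is not constant on $hU^{-\b}$, so $E \neq Z$ and $\dim E \ge \dim G - 1$. The element $g$ is not
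central because $D_\b^+ \neq 0$, so the set $\{D_\a = 1, \, D_\a^- = 0\}$ is a proper closed subset of $G$ by Lemma
\ref{lem-span} 3). Hence $E$ is a component of this set and has codimension one. The set is stable under right
multiplication by $H$ and $U^\a$, and thus so is $E$. The groups $H$, $U^\a$ and $G_\b$ generate $P = P_{\{\b\}}$,
which is the stabilizer of the line through $v_\a$. Thus $EP = E$, and Lemma \ref{lem-span} 1) gives
$g^h v_\a = v_\a$ for all $h \in E$. In particular $g$ fixes every point of the divisor $E/P$ in $G/P$.

Let $h \in E$ map to a smooth point of $E/P$. Then $g^h \in P$ fixes a hyperplane of ${\rm Lie}(G)/{\rm Lie}(P)$
pointwise, so at most one of its eigenvalues there, counted with multiplicity, differs from $1$. The semi-simple part
of $g^h$ is conjugate in $P$ to some $t \in H$ with $\o_\a(t) = 1$, that is, to $t = \b^\vee(z)$ for some $z$. The
two distinct weights $-\a$ and $-s_\b \a$ give the eigenvalues $z^c$ and $z^{-c}$, where
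$c = -\langle \a, \b^\vee \rangle$. Hence $z^c = 1$, and $z = 1$ by (\ref{eq-Cartan}). So $g^h$ is a unipotent element of $P$.
Since $P$ preserves the span of $v_\b$ and $v'_\b$, the matrix $m_\b(g^h)$ has trace $2$. By density this holds for all $h \in E$.
But on $Z$ the trace equals $2 + D_\b^+ D_\b^-$ by (\ref{eq-Gauss}). This is a contradiction. \qed

\begin{prop}\label{pr-nondegenerate}
Assume (\ref{eq-Cartan}), and let $g$ be neither central nor unipotent. Then
\[
Y_g^{\circ\circ} = \{h \in Y_g: \; D_\a^+(h) D_\a^-(h) \neq 0 \;\, \mbox{for all} \; \a \in \G\}
\]
is a non-empty subset of $Y_g^\circ$.
\end{prop}

{\bf Proof.} Call a component of $Y_g$ {\it degenerate} if $D_\a^+ D_\a^-$ vanishes on it for some $\a$. By Lemma
\ref{lem-adjacent}, it then vanishes for every $\a$. Since $Y_g \neq \emptyset$, it is enough to show that there is no
degenerate component. Note that a component of dimension greater than $\dim G - r$ is degenerate, by Lemma
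\ref{lem-transversal}.

Suppose that $Z$ is a degenerate component of the largest possible dimension. Let $\a \in \G$, and let
$\dot s_\a \in G_\a$ represent $s_\a$. For $h \in Z$, the matrix $m_\a(g^h)$ is unitriangular by (\ref{eq-Gauss}). So Lemma
\ref{lem-minors} shows that $Z \dot s_\a \subset Y_g$ and that $D_\a^+ D_\a^-$ vanishes on $Z \dot s_\a$. A component
strictly containing $Z \dot s_\a$ would have dimension greater than $\dim Z \ge \dim G - r$, so it would be degenerate,
contrary to the choice of $Z$. Thus $Z \dot s_\a$ is a degenerate component. By induction, so is $Z \dot u$ for every
$u \in W$.

If $D_\a^-$ vanishes on a component of $Y_g$, then that component is also a component of $Y_g \cap \{D_\a^- = 0\}$, and
hence is stable under right multiplication by $U^\a$. The same holds for $D_\a^+$ and $U^{-\a}$. Among the $Z \dot u$,
choose a component $Z'$ which is stable under the largest number of positive root subgroups. If $Z'$ were not stable under
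$U^\a$ for some $\a \in \G$, it would be stable under $U^{-\a}$, and $Z' \dot s_\a$ would be stable under more positive
root subgroups than $Z'$. So $Z' U = Z'$. For $h \in Z'$, Lemma \ref{lem-span} 2) now gives $g^h v_\a = v_\a$ for all
$\a \in \G$. Hence $g^h \in U$, and $g$ is unipotent, a contradiction. \qed

\begin{ex}
{\em Let $G = SL_3$ and let $g$ be a transvection. Writing $g^h = 1 + v \otimes f$, one finds that $h \in Y_g$ if and only if
$v_i f_i = 0$ for $i = 1, 2, 3$. In this case $Y_g^{\circ\circ}$ is empty.}
\end{ex}

\section{Word maps at the boundary of $\oG$}\label{sec-boundary}

\subsection{}\label{subsec-iota}
The wonderful compactification $\oG$ of the adjoint group of $G$ has an open cell isomorphic to
$\AG \times U^- \times U$. If $\t = (\t_\a)$ denotes the coordinates on $\AG$, the boundary of $\oG$ is given there by
$\prod_\a \t_\a = 0$ and the closed orbit by $\t = 0$. See \cite{DP}. We use only this chart. In any variety with a
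map to $\AG$, we write $\partial$ for the locus $\prod_\a \t_\a = 0$.

Let $e$ be the index of the coroot lattice in the coweight lattice. There is a unique homomorphism
$\iota: \TG \to H$ such that $\a(\iota(\t)) = \t_\a^{-e}$ for all $\a \in \G$. Conjugation by $\iota(\t)\i$ multiplies each
positive root coordinate by a non-constant monomial in $\t$. So for $n > 0$, the maps
\begin{equation}\label{eq-contract}
(\t, a) \longmapsto \iota(\t)^{-n} a\, \iota(\t)^{n}, \qquad (\t, b) \longmapsto \iota(\t)^{n} b\, \iota(\t)^{-n}
\end{equation}
extend to morphisms $\AG \times U \to U$ and $\AG \times U^- \to U^-$, which take the value $1$ at $\t = 0$.

\subsection{}\label{subsec-extension}
We now extend a restriction of the word map across the boundary.

\begin{prop}\label{pr-extension}
Let $w \in {\bf F}_d$ be fibred. There are morphisms
\[
\eta: \TG \times U^- \times U \longrightarrow G^d, \qquad \Phi: \AG \times U^- \times U \longrightarrow G,
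\]
defined over $\mathbb Z$, such that

1) each component of $\eta(\t, b, a)$ is a fixed word in $\iota(\t)$, $b$ and $a$;

2) $\Phi = w \circ \eta$ outside $\partial$;

3) $\Phi(0, b, a) = ba$ and $\Phi(\t, 1, a) \in U$ for all $\t, b, a$.
\end{prop}

{\bf Proof.} Take $\nu, i, j$ as in Definition \ref{dfn-fibred}. Let $n_+$ be the greatest height of an occurrence of
$X_i^{\pm 1}$, and let $n_-$ be the least height of an occurrence of $X_j^{\pm 1}$. Since $\nu(w) = 0$, for any
$y, u_1, \ldots, u_d \in G$ one has
\begin{equation}\label{eq-rewrite}
w\bigl(u_1 y^{\nu(X_1)}, \ldots, u_d y^{\nu(X_d)}\bigr) = \prod_{s=1}^{\ell} \bigl(y^{n_s} u_{i_s} y^{-n_s}\bigr)^{\epsilon_s}.
\end{equation}
Put $y = \iota(\t)$, $\tilde a = y^{-n_+} a y^{n_+}$ and $\tilde b = y^{-n_-} b y^{n_-}$. If $i \neq j$, take
$u_i = \tilde a$ and $u_j = \tilde b$. If $i = j$, take $u_i = \tilde b \tilde a$. Let all the other $u_k$ be $1$, and let
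$\eta(\t, b, a)$ be the $d$-tuple on the left of (\ref{eq-rewrite}).

The right hand side of (\ref{eq-rewrite}) is then a product of factors $y^{-n} a^{\pm 1} y^{n}$ and
$y^{n} b^{\pm 1} y^{-n}$ with $n \ge 0$. Exactly one factor of each kind has $n = 0$. By (\ref{eq-contract}), the product
extends to a morphism $\Phi$ on $\AG \times U^- \times U$, and $\Phi(0, b, a)$ is the product of $a^{\pm 1}$ and
$b^{\pm 1}$ in some order. After substituting $a\i$ for $a$ or $b\i$ for $b$ if necessary, it is $ba$ or $ab$. In the second case,
replace $\eta$ and $\Phi$ by their conjugates $\eta^a$ and $\Phi^a$. Finally, when $b = 1$ all factors lie in $U$. \qed

\subsection{}
Fix a fibred word $w$. Let $\mathcal N = \AG \times U^- \times U \times G$, and define
\[
\Theta: \mathcal N \longrightarrow G: \;\; (\t, b, a, h) \longmapsto h\, \Phi(\t, b, a)\, h\i.
\]
For $g \in G$, let $\cx_g$ be the scheme-theoretic fiber $\Theta\i(g)$. A point of $\cx_g \setminus \partial$ gives a
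solution
\begin{equation}\label{eq-solution}
w\bigl(h\, \eta(\t, b, a)\, h\i\bigr) = g.
\end{equation}
By Proposition \ref{pr-extension} 3), projection to $G$ identifies the set of points of $\cx_g$ over $\t = 0$ with $Y_g$.

\begin{prop}\label{pr-closure}
Let $g$ be non-central. Then $\cx_g \to \AG$ is smooth at every point of $Y_g^\circ$. Exactly one irreducible component
$\cx_g^*$ of $\cx_g$ meets $Y_g^\circ$. It contains $Y_g^\circ$ and is not contained in $\partial$.
\end{prop}

{\bf Proof.} By Lemma \ref{lem-transversal}, the restriction of $\Theta$ to $\t = 0$ is smooth at the points of
$Y_g^\circ$. Hence so is $(\t, \Theta): \mathcal N \to \AG \times G$, and the first statement follows by base change. In
particular each point of $Y_g^\circ$ lies on only one component of $\cx_g$. Since $Y_g^\circ$ is non-empty and irreducible by
Proposition \ref{pr-irreducible}, this component is the same for all points. Its image in $\AG$ is dense, because smooth
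morphisms are open. \qed

\subsection{}
We can now treat algebraic groups.

\begin{thm}\label{thm-large}
Let $w$ be a fibred word, and let $G$ be a split simply connected simple group over a large field ${\bf k}$. Then every
non-central element of $G({\bf k})$ lies in $w(G({\bf k}))$.
\end{thm}

{\bf Proof.} Let $g \in G({\bf k})$ be non-central. By Propositions \ref{pr-irreducible} and \ref{pr-closure}, the smooth
locus of the ${\bf k}$-scheme $\cx_g$ has a ${\bf k}$-point in $Y_g^\circ$. The connected component of the smooth locus through this
point is a smooth irreducible ${\bf k}$-variety which is not contained in $\partial$. As ${\bf k}$ is large, it has a
${\bf k}$-point outside $\partial$. Now apply (\ref{eq-solution}). \qed

\begin{cor}\label{cor-closed}
Let ${\bf k}$ be algebraically closed.

1) Every fibred word is surjective on every connected semi-simple group of adjoint type over ${\bf k}$.

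2) Every Engel word is surjective on every connected semi-simple group over ${\bf k}$.
\end{cor}

{\bf Proof.} Surjectivity of a word map passes to direct products and to quotients. Part 1) follows from Theorem
\ref{thm-large}, since a non-identity element of an adjoint simple group lifts to a non-central element of the simply
connected cover.

For 2), we may assume that $G$ is simple and simply connected. By Lemma \ref{lem-words} in the Appendix and Theorem
\ref{thm-large}, only the central elements remain, and for them we recall the known argument (see \cite{Go}). Let
$\dot c$ represent a Coxeter element $c \in W$. Since $1$ is not an eigenvalue of $c$, the endomorphism
$t \mapsto [t, \dot c]$ of $H$ is surjective. Its $n$-th iterate is $t \mapsto e_n(t, \dot c)$. So $H \subset e_n(G)$. \qed

\section{Finite groups of Lie type}\label{sec-finite}

\subsection{}\label{subsec-Frobenius}
Let ${\bf k} = \overline{\mathbb F}_p$, let $q$ be a power of $p$, and let $\Fr_q$ be the standard Frobenius map. Let
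$\theta$ be a graph automorphism of $G$, possibly trivial, or the special isogeny of $B_2$ or $F_4$ for $p = 2$, or that of
$G_2$ for $p = 3$. Put $F = \Fr_q \circ \theta$. There are a permutation $\sigma$ of $\G$ and powers $q_\a$ of $p$ such that
\[
F(x_{\pm \a}(s)) = x_{\pm \sigma(\a)}(s^{q_\a}), \qquad \a \in \G.
\]
Apart from a few small groups, the finite simple groups of Lie type are the quotients of the groups $G^F$ by their centers.
See \cite{St}.

Let $F$ act on $\AG$ by $F(\t)_{\sigma(\a)} = \t_\a^{q_\a}$, and define the action of $\theta$ in the same way. The
homomorphisms $F \circ \iota$ and $\iota \circ F$ agree modulo the center of $G$. Since $\TG$ is connected, they are equal. By
Proposition \ref{pr-extension}, $F$ therefore commutes with $\eta$, $\Phi$ and $\Theta$. So for $g \in G^F$, the map $F$ is a
homeomorphism of $\cx_g$ preserving $\partial$ and $Y_g$, and an $F$-fixed point of $\cx_g \setminus \partial$ gives a solution
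(\ref{eq-solution}) in $G^F$.

For $g \in U$, we will also use the closed subscheme
\[
\cx'_g = \{(\t, 1, a, 1) \in \mathcal N: \; \Phi(\t, 1, a) = g\} \subset \cx_g.
\]

\begin{lem}\label{lem-stable}
Let $g \in G^F$.

1) If $g$ is neither central nor unipotent, then $F(\cx_g^*) = \cx_g^*$.

2) If $g \in U$, then $\cx'_g$ has an $F$-stable irreducible component which is not contained in $\partial$.
\end{lem}

{\bf Proof.} 1) By (\ref{eq-Gauss}), for $h \in Y_g$ one has $D_{\sigma(\a)}^\pm(F(h)) = D_\a^\pm(h)^{q_\a}$. The Dynkin
diagram is connected, so $\sigma$ either preserves $\G_+$ and $\G_-$ or exchanges them. In the first case
$F(Y_g^\circ) = Y_g^\circ$. In the second case $\sigma$ fixes no simple root. Then $G^F$ is of type ${}^2A_{2n}$, ${}^2B_2$,
${}^2G_2$ or ${}^2F_4$, and (\ref{eq-Cartan}) holds. By Proposition \ref{pr-nondegenerate}, $Y_g^{\circ\circ}$ is a non-empty
subset of $Y_g^\circ$, and it is $F$-stable. In both cases $F(\cx_g^*)$ is an irreducible component of $\cx_g$ which meets
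$Y_g^\circ$. It equals $\cx_g^*$ by Proposition \ref{pr-closure}.

2) By Proposition \ref{pr-extension} 3), the map $(\t, a) \mapsto (\t, \Phi(\t, 1, a))$ from $\AG \times U$ to itself is
\'etale at $(0, g)$. So $\cx'_g \to \AG$ is \'etale at the point $(0, 1, g, 1)$. This point is fixed by $F$, and the unique
component of $\cx'_g$ through it has the required properties. \qed

\subsection{}
To intersect with the graph of $F$ we use the following consequence of Hrushovski's twisted Lang--Weil estimate
\cite[Theorem 1.1]{Hr}; see \cite{SV} for a geometric proof.

\smallskip

{\it For every $N$ there is $q_0(N)$ with the following property. Let $q \ge q_0(N)$ be a power of a prime $p$. Let
$V \subset \mathbb A^n$ and $C \subset V \times \Fr_q(V)$ be irreducible closed subvarieties over $\overline{\mathbb F}_p$
of the same dimension, such that both projections of $C$ are dominant and quasi-finite. If $n$ and the degrees of $V$ and $C$
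are at most $N$, then $(z, \Fr_q(z)) \in C$ for some $z \in V$.}

\smallskip

\noindent
When $\theta$ is an automorphism, the classical estimate of Lang and Weil \cite{LW} can be used instead.

\begin{thm}\label{thm-finite}
Let $w$ be a fibred word and let $r \ge 1$. There is $q_0 = q_0(w, r)$ such that, whenever $G$ has rank at most $r$ and
$q \ge q_0$, the set $w(G^F)$ contains every non-central element of $G^F$. In particular, $w$ is surjective on all but
finitely many finite simple groups of Lie type of rank at most $r$.
\end{thm}

{\bf Proof.} We may fix the root system. Let $g \in G^F$ be non-central. If $g$ is unipotent, we may assume that
$g \in U$, because $U^F$ is a Sylow $p$-subgroup of $G^F$ and $w(G^F)$ is stable under conjugation. By Lemma
\ref{lem-stable} and Proposition \ref{pr-closure}, there is an irreducible component $K$ of $\cx_g \setminus \partial$ or of
$\cx'_g \setminus \partial$ such that $F(K) = K$.

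Fix a closed embedding over $\mathbb Z$ of the affine scheme $\mathcal N \setminus \partial$ in an affine space. Since
$\Theta$ is defined over $\mathbb Z$, the schemes $\cx_g \setminus \partial$ and $\cx'_g \setminus \partial$ are given by
equations whose number and degrees are bounded independently of $p$, $q$ and $g$. By B\'ezout's theorem the degree of $K$ is
bounded. The map $\theta$ is given by polynomials of bounded degree, since the graph automorphisms are defined over
$\mathbb Z$ and the special isogenies occur only for $p \le 3$. Put
\[
V = \theta(K) = \Fr_q\i(K), \qquad C = \{(\theta(x), x): \; x \in K\} \subset V \times \Fr_q(V).
\]
These are irreducible closed varieties of bounded degree, and both projections of $C$ are bijective. So for $q \ge q_0$ there is
$x \in K$ with $x = \Fr_q(\theta(x)) = F(x)$. By $\S$\ref{subsec-Frobenius}, $g \in w(G^F)$.

Every non-identity element of the simple quotient of $G^F$ lifts to a non-central element of $G^F$, and only finitely many
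groups of rank at most $r$ have $q < q_0$. This proves the last statement. \qed

\begin{cor}
For all $n$ and $r$, the Engel word $e_n$ is surjective on every sufficiently large finite simple group of Lie type of rank
at most $r$.
\end{cor}

\section{Appendix}

\subsection{}\label{subsec-app-minors}
We prove the properties of the matrices $m_\a$ used above. For facts on the modules $V_\a$, see \cite{Ja}. For $a \in U$ and
$b \in U^-$, let $a_\a$ and $b_\a$ be their coordinates at the roots $\a$ and $-\a$. They do not depend on the order of the
root subgroups, since $\a$ is simple.

\begin{lem}\label{lem-minors}
Let $\a, \b \in \G$ be distinct, and let $x \in G$.

1) $m_\a(x^{\varphi_\a(l)}) = l\i m_\a(x) l$ for $l \in SL_2$. In particular, passing from $x$ to $x^{x_{-\a}(s)}$ adds
$s \D_\a^+$ to $\D_\a$ and fixes $\D_\a^+$, and passing to $x^{x_\a(s)}$ subtracts $s \D_\a^-$ from $\D_\a$ and fixes
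$\D_\a^-$. Conjugation by $H$ fixes $\D_\a$ and rescales $\D_\a^\pm$.

2) The functions $\D_\a$, $\D_\a^+$ and $\D_\a^-$ are invariant under conjugation by $G_\b$, $U^\b$ and $U^{-\b}$
respectively. If $\a$ and $\b$ are not adjacent, then $m_\a$ is invariant under conjugation by $G_\b$.

3) If $\a \in J \subset \G$, then $m_\a$ is constant on $U_J^- x U_J$. For $b \in U^-$, $t \in H$ and $a \in U$,
\begin{equation}\label{eq-Gauss}
m_\a(bta) = \begin{pmatrix} 1 & 0 \\ b_\a & 1 \end{pmatrix}
\begin{pmatrix} \o_\a(t) & 0 \\ 0 & (\o_\a - \a)(t) \end{pmatrix}
\begin{pmatrix} 1 & a_\a \\ 0 & 1 \end{pmatrix}.
\end{equation}

4) The map $(\D_\a)_{\a \in \G}: G \to \AG$ is smooth along its fiber over $(1, \ldots, 1)$, and this fiber is
$U^-U \cong U^- \times U$.
\end{lem}

{\bf Proof.} The only weights of $V_\a$ in $\o_\a + \mathbb Z \a$ are $\o_\a$ and $\o_\a - \a$. So the span of $v_\a$ and
$v'_\a$ is the standard representation of $G_\a$, and the sum of the other weight spaces is stable under $HG_\a$. This gives 1).

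The vectors $v_\a$ and $\xi_\a$ are fixed by $G_\b$. For $n > 0$, $\o_\a - \a + n\b$ is not a weight of $V_\a$. Hence $v'_\a$ is fixed
by $U^\b$ and $\xi'_\a$ by $U^{-\b}$. If $\langle \a, \b^\vee \rangle = 0$, both have weight zero for $G_\b$, so they are fixed by
$G_\b$. This gives 2). For the same reason $U_J$ fixes $v_\a, v'_\a$ and $U_J^-$ fixes $\xi_\a, \xi'_\a$ when $\a \in J$.
Taking $J = \{\a\}$, we obtain (\ref{eq-Gauss}).

For $u \in W$, the function $\D_\a$ vanishes on $U^- \dot u B$ unless $u \o_\a = \o_\a$. So the open cell
$U^- \times H \times U$ is the set where no $\D_\a$ vanishes. On it, the map in 4) is the projection to $H$ followed by the
isomorphism $(\o_\a): H \to \TG$. \qed

\smallskip

The {\it transposition} $x \mapsto x^T$ is the anti-automorphism of $G$ which fixes $H$ pointwise and exchanges $x_\a(s)$ with
$x_{-\a}(s)$ for $\a \in \G$. By (\ref{eq-Gauss}), it transposes $m_\a$. Hence $h \mapsto (h^T)\i$ maps $Y_g$ onto $Y_{g^T}$ and
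exchanges $D_\a^+$ with $D_\a^-$. Formula (\ref{eq-Gauss}) also shows that for $\a \in J$, the restriction of $m_\a$ to the group
generated by the $G_\b$, $\b \in J$, is the matrix $m_\a$ of that group.

\begin{lem}\label{lem-span}
Let $\a \in \G$ and $x \in G$.

1) If $\D_\a^-(x^u) = 0$ for all $u \in U$, then $x v_\a = \D_\a(x) v_\a$.

2) If $\D_\a(x^u) = 1$ for all $u \in U$, then $x v_\a = v_\a$.

3) If $x$ is not central, then neither $\D_\a^+$ nor $\D_\a^-$ vanishes on the whole conjugacy class of $x$.
\end{lem}

{\bf Proof.} One has $\D_\a^-(x^u) = (u \xi'_\a)(x v_\a)$ and $\D_\a(x^u) = (u \xi_\a)(x v_\a)$. The simple module $V_\a^*$ is
generated by $\xi_\a$ under the distribution algebra of $U$. This algebra is generated by the divided powers of the simple root
vectors. The only one of positive degree that does not kill $\xi_\a$ is the root vector of $\a$, which sends it to $\pm \xi'_\a$.
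So $U \xi_\a$ spans $V_\a^*$, and $U \xi'_\a$ spans the annihilator of $v_\a$. Parts 1) and 2) follow, since
$(u\xi_\a)(v_\a) = 1$.

If $\D_\a^-$ vanishes on the class of $x$, then by 1) the class lies in a proper parabolic subgroup. The intersection of the
conjugates of this subgroup is a proper normal subgroup of $G$, so $x$ is central. For $\D_\a^+$, apply the transposition. \qed

\subsection{}
Finally we give examples of fibred words.

\begin{lem}\label{lem-words}
Let $Y_1, \ldots, Y_n \in \{X_1, \ldots, X_d\}$, where $n \ge 2$ and $Y_1 \neq Y_2$. Define $c_2 = [Y_1, Y_2]$ and
$c_k = [c_{k-1}, Y_k]$ for $k \ge 3$. Then $c_n$ is fibred. In particular, the Engel words are fibred.
\end{lem}

{\bf Proof.} Let $\nu(Y_1) = 1$, and let $\nu$ be $-1$ on the other letters. Expand $c_k$ without making cancellations, and let
$S_k$ be the multiset of heights of the occurrences of $Y_1^{\pm 1}$. Then $S_2 = \{0, -1\}$. Since $\nu(c_{k-1}) = 0$, the
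heights in $c_{k-1}\i$ are the same as those in $c_{k-1}$. Therefore
\[
S_k = \begin{cases} S_{k-1} \cup (S_{k-1} + 1) \cup \{0, 0\} & \mbox{if} \; Y_k = Y_1, \\
S_{k-1} \cup (S_{k-1} - 1) & \mbox{if} \; Y_k \neq Y_1. \end{cases}
\]
By induction, $\max S_k \ge 0$ and $\min S_k \le -1$, and each of them has multiplicity one. \qed

\begin{rmk}\label{rmk-Brown}
{\em Let $w \in {\bf F}_2$ be non-trivial and cyclically reduced, and let $\nu$ be a homomorphism of
$\langle X_1, X_2 \mid w \rangle$ onto $\mathbb Z$ with finitely generated kernel. Brown's criterion \cite[\S 4]{Br} says that the cyclic
sequence $\nu(z_1 \cdots z_s)$ attains its maximum and its minimum exactly once if $\nu$ is non-zero on both letters, and exactly
twice otherwise. Taking for $X_i = X_j$ either letter in the first case, and the letter killed by $\nu$ in the second, one sees that
$w$ is fibred. By \cite{DT}, such a $\nu$ exists for a proportion of the cyclically reduced words of length $\ell$ which stays
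bounded away from $0$ as $\ell \to \infty$. So the results of $\S$\ref{subsec-results} hold for a positive proportion of these words.}
\end{rmk}

\end{document}
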